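\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\nF}[1]{\lVert #1\rVert_{\mathrm F}}
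\newcommand{\nL}[1]{\lVert #1\rVert_{L^2}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textit{#1}}.}

\title{Spectral outliers are localized: sample correlation matrices\\ and random matrices with independent signs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that spectral outliers have a local origin in every real symmetric $N\times N$ random matrix whose off-diagonal entries carry independent uniform signs. The absolute values of the entries are arbitrary: nothing is assumed about moments, homogeneity, sparsity, short cycles or a limiting spectral distribution. The eigenvectors belonging to any part of the spectrum all put a constant fraction of their mass on one set of coordinates, whose size is at most a polylogarithmic factor times the number of nearby eigenvalues. Moreover, every eigenvalue is detected from a single coordinate by $O(\log\log N)$ applications of the matrix, and this order is optimal. For sample correlation matrices of sign-symmetric data, with arbitrary tails and arbitrarily dependent volatilities, every isolated spike is therefore carried by a few features or observations, and the largest eigenvalue is given to first order by a local formula. For random signings of graphs, local convergence at radius $\gg\log\log N$ implies convergence of the spectrum.
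\end{abstract}

\tableofcontents

\section{Introduction}

Consider a real $p\times n$ data matrix $X=(x_{i\mu})$ with nonzero rows $\mathbf x_1,\dots,\mathbf x_p\in\R^n$. Rows are features and columns are observations. The uncentered sample correlation matrix is
\begin{equation}\label{def:R}
R=YY^\top,\qquad Y^\top=\big(\mathbf x_1/\|\mathbf x_1\|,\dots,\mathbf x_p/\|\mathbf x_p\|\big).
\end{equation}
Our only assumption on the data is \emph{sign symmetry}:
\begin{equation}\label{ass:sign}
\text{given }(|x_{i\mu}|),\text{ the signs of the nonzero entries are independent and uniform.}
\end{equation}
It holds for independent symmetric entries with arbitrary laws. It is preserved when these entries are multiplied by any volatility field independent of them, and it passes from $X$ to $Y$. We ask what can produce an outlying eigenvalue of $R$.

For centered i.i.d.\ entries with a finite fourth moment and $p/n\to\phi\in(0,\infty)$, there are no outliers \cite{Jiang}. Li, Lin, Liu, Xie and Zhao \cite{LLLXZ} recently treated entries of finite variance. If the tail index lies in $(2+\frac2{k+1},2+\frac2k)$ for an integer $k>1+\sqrt\phi$, they show that the largest eigenvalue converges to $k(1+\frac{\phi}{k-1})$. The cause is a collision of $k$ large entries in one column. They also point out the analogy with random regular graphs, whose outliers are caused by small subgraphs \cite{Friedman,CGTV}.

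The same pattern has been found in other models. Outliers of heavy-tailed Wigner and covariance matrices come from single large entries \cite{ABP}, and those of critical Erd\H{o}s--R\'enyi graphs come from vertices of large degree \cite{ADK1,TY}. Alt, Ducatez and Knowles \cite{ADK2} proved that the outlier eigenvectors of these graphs are \emph{semilocalized}: a positive fraction of their mass lies on a set of vertices about as large as the number of nearby eigenvalues. Buc-d'Alch\'e and Knowles \cite{BK} proved semilocalization for inhomogeneous random graphs, and Shou and van Handel \cite{SvH} found a localization transition at the edge of Gaussian matrices with a regular sparsity pattern.

To locate outliers precisely, one usually compares the matrix with a solvable object, such as a mean-field law or an operator on a tree. For a general matrix no such object is available. The comparison with free probability in \cite{BBvH,BvH} is sharp when the entries are small, a condition that excludes collisions. The norm estimates of \cite{Seginer,LvHY,LS,TwoSided} allow large entries, but they lose a constant factor and so cannot separate an outlier from the bulk edge. It is thus natural to ask whether the local origin of outliers is a property of the solvable examples or a general theorem. For deterministic matrices it is false, as the trivial eigenvalue of an expander shows.

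In this paper we prove that it is a general theorem as soon as the signs are random. Section~\ref{sec:main} states the result for arbitrary symmetric matrices, and Sections~\ref{sec:corr} and~\ref{sec:signings} apply it to sample correlation matrices and to graphs.

\subsection{Semilocalization and locality}\label{sec:main}

Call a real symmetric $N\times N$ random matrix $H$ \emph{sign-symmetric} if, given its diagonal and the absolute values of its entries, the signs of the nonzero entries above the diagonal are independent and uniform. For $I\subset\R$, define
\[
\nu_u(I):=\langle \be_u,\one_I(H)\be_u\rangle,\qquad \fn(I):=\sum\nolimits_u\nu_u(I).
\]
Thus $\nu_u$ is the spectral measure at the coordinate $u$, and $\fn(I)$ counts the eigenvalues in $I$. We measure spectral distances in units of the largest off-diagonal row norm, and set
\[
\varsigma:=\max_u\Big(\sum\nolimits_{v\ne u}H_{uv}^2\Big)^{1/2}\le\|H\|,\qquad I^\eps:=\{x\in\R:\operatorname{dist}(x,I)\le\eps\varsigma\}.
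\]

\begin{theorem}[Universal semilocalization]\label{thm:main}
For every $\eps\in(0,1)$ there are $c>0$ and $N_0$ with the following property. Let $H$ be sign-symmetric of size $N\ge N_0$. With probability at least $1-\exp(-c\log^2N)$, the following hold simultaneously for all $I\subset\R$.
\begin{enumerate}
\item There is a set $U\subset[N]$ with $|U|\le(\log N)^{65}\,\fn(I^\eps)$ such that every unit eigenvector $\psi$ with eigenvalue in $I$ satisfies
\[
\sum\nolimits_{u\in U}\psi(u)^2\ge c .
\]
\item The eigenvalues in $I$ are visible from individual coordinates:
\[
\fn(I)\le(\log N)^{65}\,\big|\{u:\nu_u(I^\eps)\ge(\log N)^{-65}\}\big| .
\]
\end{enumerate}
\end{theorem}

Summing the inequality in (i) over an eigenbasis gives $|U|\ge c\,\fn(I)$. Hence the size of $U$ is optimal up to the logarithmic factor and the enlargement of $I$. We have not optimized the exponent $65$.

By (i), a unit eigenvector with eigenvalue $\lambda$ satisfies
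\[
\|\psi\|_\infty^2\ge\frac{c}{(\log N)^{65}\,\fn([\lambda-\eps\varsigma,\lambda+\eps\varsigma])}.
\]
So an isolated simple eigenvalue has an eigenvector with constant mass on polylogarithmically many coordinates. Conversely, one completely delocalized eigenvector forces $N^{1-o(1)}$ nearby eigenvalues. In (ii), linear algebra alone provides a coordinate that sees a given eigenvalue with mass $1/N$. The improvement to $(\log N)^{-65}$ makes the spectrum a local quantity. Write $\cK_k(B,\ba):=\operatorname{span}\{\ba,B\ba,\dots,B^k\ba\}$.

\begin{corollary}[Locality of the spectrum]\label{cor:local}
For every $\eps\in(0,1)$ there are $c,C,N_0>0$ such that the following holds with probability at least $1-\exp(-c\log^2N)$, for every sign-symmetric $H$ of size $N\ge N_0$ and every integer $k\ge C\log\log N$. For each eigenvalue $\lambda$ there are a coordinate $u$ and a unit vector $\xi\in\cK_k(H,\be_u)$ with $\|(H-\lambda)\xi\|\le\eps\|H\|$. Moreover,
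\begin{equation}\label{eq:norm}
\max_u\|H^k\be_u\|^{1/k}\le\|H\|\le(1+\eps)\max_u\|H^k\be_u\|^{1/k}.
\end{equation}
\end{corollary}

For i.i.d.\ entries, Seginer's theorem \cite{Seginer} gives \eqref{eq:norm} in expectation with $k=1$ and a universal constant in place of $1+\eps$. At depth $\log\log N$, the constant becomes sharp and all assumptions on the absolute values disappear.

Section~\ref{sec:sharp} shows that this depth is optimal and that the mass $c$ cannot be replaced by $1-o(1)$. It also shows that sign symmetry cannot be weakened to independence and centering. In particular, our results do not contain those of \cite{LLLXZ}, which give explicit limits for i.i.d.\ entries without symmetry.

\subsection{Sample correlation matrices}\label{sec:corr}

Return to \eqref{def:R}. Put $N=p+n$, and let $\lambda_1\ge\dots\ge\lambda_p$ be the eigenvalues of $R$. The strength of the largest collision is measured by
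\[
\fc:=1\vee\max\nolimits_\mu\|Y\be_\mu\|^2\le\lambda_1 .
\]
Let $\ba_1,\dots,\ba_N\in\R^p$ list the $p$ coordinate vectors $\be_i$ and the $n$ rescaled columns $\fc^{-1/2}Y\be_\mu$. For an eigenvector $\bv$ of $R$, the numbers $\langle\bv,\ba_u\rangle$ are the loadings of the features and the rescaled scores of the observations. Let $\fn^R$ count eigenvalues of $R$, and for $I\subset[0,\infty)$ set
\[
I_\eps:=\bigcup\nolimits_{\lambda\in I}\big[\lambda-\eps(\lambda+\fc),\,\lambda+\eps(\lambda+\fc)\big].
\]

\begin{theorem}[Sample correlation matrices]\label{thm:corr}
For every $\eps\in(0,1)$ there are $c,C,N_0>0$ such that, under \eqref{ass:sign} and for $N\ge N_0$, the following hold with probability at least $1-\exp(-c\log^2N)$.
\begin{enumerate}
\item For every $I\subset[0,\infty)$ there is $U\subset[N]$ with $|U|\le(\log N)^{65}\fn^R(I_\eps)$ such that $\sum_{u\in U}\langle\bv,\ba_u\rangle^2\ge c$ for all unit eigenvectors $\bv$ with eigenvalue in $I$.
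\item For every $I\subset[0,\infty)$,
\[
\fn^R(I)\le(\log N)^{65}\,\big|\{u:\|\one_{I_\eps}(R)\ba_u\|^2\ge(\log N)^{-65}\}\big|.
\]
\item Let $k\ge C\log\log N$. For each eigenvalue $\lambda$ there are $u$ and a unit vector $\xi\in\cK_k(R,\ba_u)$ with $\|(R-\lambda)\xi\|\le\eps\lambda_1$. Moreover,
\[
\max_u\langle\ba_u,R^k\ba_u\rangle^{1/k}\le\lambda_1\le(1+\eps)\max_u\langle\ba_u,R^k\ba_u\rangle^{1/k}.
\]
\end{enumerate}
\end{theorem}

There is no restriction on $p/n$, and the variance may be infinite. Heavy tails and common volatility shocks can create spikes that resemble factors. By (i), an isolated spike of this kind always has a loading or a score of inverse polylogarithmic size. Part (iii) applies at both edges and inside gaps.

The proof uses only that $Y$ is sign-symmetric and that $\fc$ is its largest squared row or column norm. It therefore applies equally to sample covariance matrices. It also applies to $Y^\top Y$, which covers $\lambda_n$ when $p>n$.

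\subsection{Random signings of graphs}\label{sec:signings}

A \emph{signing} of a graph is its adjacency matrix with a sign attached to each edge. Balls are understood as induced rooted subgraphs.

\begin{corollary}[From local to spectral convergence]\label{cor:sign}
Let $H_N$ be a uniformly random signing of a graph $\mathcal G_N$ on $N$ vertices, and let $k_N/\log\log N\to\infty$.
\begin{enumerate}
\item Suppose that every ball of radius $k_N$ in $\mathcal G_N$ is isomorphic to the ball of that radius in a fixed infinite, connected, locally finite, vertex-transitive graph $\Gamma$. Let $\Sigma$ be the closure of the union of the spectra of all signings of $\Gamma$. Then the spectrum of $H_N$ converges to $\Sigma$ in probability, in the Hausdorff distance.
\item Suppose that $\mathcal G_N$ has maximal degree $d_N\ge2$ and that every ball of radius $k_N$ contains at most one cycle. Then $\|H_N\|\le(2+o_{\Prob}(1))\sqrt{d_N-1}$.
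\end{enumerate}
\end{corollary}

In (i), the graph $\Gamma$ may be nonamenable and full of short cycles, and the spectra of the unsigned graphs play no role. For regular graphs of fixed degree, Mohanty, O'Donnell and Paredes \cite{MOP} proved (ii) under the condition $k_N\gg(\log\log N)^2$. Our radius is of the optimal order.

\subsection{Proof strategy and organization}

Conjugating $H$ by a diagonal sign matrix preserves its law. Because of this gauge symmetry, each Fourier character that occurs in an entry $f(H)_{uv}$ is indexed by an edge set joining $u$ to $v$. The same observation underlies the proofs of disorder chaos in spin glasses by Chatterjee \cite{Chatterjee} and by Chen, Kim and Sen \cite{CKS}. Here it suggests that the projection on a delocalized outlier would have to be very sensitive to the signs. We show that it can nevertheless be chosen stably.

Section~\ref{sec:hardy} proves the sensitivity in the form of a Hardy-type inequality. Since the graph of nonzero entries may be complete, graph distance is of no use. Instead we select a path inside each Fourier set and integrate by parts along it, edge by edge. Section~\ref{sec:semi} constructs the stable object, a density matrix that minimizes an entropy-regularized convex functional penalizing localization. The inequality forces this minimizer to be negligible, and the minimax theorem then produces the set $U$. Section~\ref{sec:cons} derives the remaining results. Appendix~\ref{app} contains a concentration estimate.

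\subsection{Notation and conventions}

We write $[N]=\{1,\dots,N\}$. The Euclidean and operator norms are denoted by $\|\cdot\|$, and the Frobenius norm by $\nF{\cdot}$. For a random matrix, $\nL{W}^2:=\E\nF{W}^2$. A scalar stands for the corresponding multiple of the identity. An \emph{edge} is any unordered pair of distinct elements of $[N]$. Constants $c,C>0$ may change from line to line. They depend only on the parameter $L$ in Section~\ref{sec:hardy}, and only on $\eps$ elsewhere.

\section{A Hardy-type inequality for covariant matrices}\label{sec:hardy}

Fix a real diagonal matrix $D$ and weights $b_{uv}=b_{vu}\ge0$ with $b_{uu}=0$ and
\begin{equation}\label{eq:rows}
\sum\nolimits_vb_{uv}^2\le1,\qquad u\in[N].
\end{equation}
Let $\sigma=(\sigma_e)$ be independent uniform signs indexed by the edges, and put
\[
H=D+\sum\nolimits_e\sigma_eB_e,\qquad B_e:=b_e(\be_v\be_w^\top+\be_w\be_v^\top),\qquad e=\{v,w\}.
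\]
For a function $f$ of $\sigma$ and an edge set $S$, let $f^{[S]}$ be $f$ evaluated after flipping the signs in $S$. Define
\[
\partial_ef:=\tfrac12\big(f-f^{[e]}\big),\qquad \cE(W):=\sum\nolimits_e\nL{\partial_eW}^2 .
\]
The operator $\partial_e$ is the orthogonal projection onto the span of the characters $\sigma_S=\prod_{e'\in S}\sigma_{e'}$ with $e\in S$. A matrix-valued function $W$ is \emph{covariant} if, for every $s\in\{\pm1\}^N$, the substitution $\sigma_{uv}\mapsto s_us_v\sigma_{uv}$ turns $W$ into $\diag(s)W\diag(s)$. Functions of $H$ are covariant, and so are products of covariant matrices.

Fix $E\in\R$, $\eta\in(0,1]$ and $L\ge1$. Set
\[
G:=(H-E-\ii\eta)^{-1},\qquad K:=-\ii\eta G,\qquad A:=\frac{(H-E)^2}{(H-E)^2+\eta^2}.
\]
Then $G^\top=G$, $\|K\|\le1$, and $A=1-\operatorname{Re}K=(1-K)^*(1-K)$. The coordinates that resonate with the energy $E$ are measured by
\begin{equation}\label{def:Z}
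h_u:=\big(\|G\be_u\|^2+\|G^2\be_u\|^2\big)^{1/2},\qquad z_u:=(h_u-L)_+^2\le2\eta^{-4},\qquad Z:=\sum\nolimits_uz_u .
\end{equation}
For a positive semidefinite $\rho$, its mass on the $M$ heaviest coordinates is
\[
\Phi_M(\rho):=\max\Big\{\sum\nolimits_u\theta_u\rho_{uu}:\ \theta\in[0,1]^N,\ \sum\nolimits_u\theta_u\le M\Big\}.
\]

\begin{proposition}[Hardy-type inequality]\label{prop:hardy}
There is $C_0=C_0(L)\ge1$ with the following property. Let $W$ be a real covariant $N\times N$ matrix, and put $\rho=WW^\top$ and $t=\Tr\rho$. For every $M\ge\eta^{-8}$,
\[
\E t\le C_0\,\mathcal Q,\qquad \mathcal Q:=\E\Big[\Tr A\rho+\Phi_M(\rho)+\frac{Zt}{M}\Big]+\eta^4\big(\E t+\cE(W)\big).
\]
\end{proposition}

In words, if $W$ lives near the energy $E$ and is spread over many more than $Z$ coordinates, then $\cE(W)$ is at least of order $\eta^{-4}\E t$. Section~\ref{sec:cut} introduces cutoffs that remove the resonant coordinates. Section~\ref{sec:step} estimates one integration by parts, and Section~\ref{sec:fourier} sums these steps.

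\subsection{Resolvent cutoffs}\label{sec:cut}

Define
\[
\bar h_u^2:=h_u^2+\sum\nolimits_wb_{uw}^2h_w^2,\qquad \chi_u:=\min\{1,(3-\bar h_u/L)_+\}.
\]
Thus $\chi_u>0$ implies $\bar h_u<3L$, and $\chi_u<1$ implies $\bar h_u>2L$. Put $\bar z_u:=z_u+\sum_wb_{uw}^2z_w$. Minkowski's inequality gives $\bar h_u\le\sqrt2L+\bar z_u^{1/2}$. Consequently,
\begin{equation}\label{eq:zbar}
\bar h_u^2\,\one\{\bar h_u>2L\}\le12\bar z_u,\qquad \bar z_u\le4\eta^{-4},\qquad\sum\nolimits_u\bar z_u\le2Z .
\end{equation}

\begin{lemma}[One sign flip]\label{lem:flip}
Let $e=\{v,w\}$, and write $f'=f^{[e]}$. For every $x\in[N]$,
\begin{align}
|h_x'-h_x|&\le6b_e\big(h_vh_x'+h_w\min\{h_v',h_x'\}\big),\label{eq:flip1}\\
\chi_x-\chi_x'&\le36\,b_e(h_v+h_w).\label{eq:flip2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:flip}]
The resolvent identity gives
\[
G'-G=2\sigma_eGB_eG',\qquad G'^2-G^2=2\sigma_e\big(G^2B_eG'+GB_eG'^2\big).
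\]
For $a,a'\in\{1,2\}$ we have
\[
\|G^aB_eG'^{a'}\be_x\|\le b_e\big(h_v|(G'^{a'})_{wx}|+h_w|(G'^{a'})_{vx}|\big).
\]
Since $G'$ is symmetric, $|(G'^{a'})_{yx}|\le\min\{h_y',h_x'\}$. This proves \eqref{eq:flip1}.

Put $\alpha=6b_e(h_v+h_w)$. The bound \eqref{eq:flip2} is trivial if $\alpha>1/2$ or $\chi_x=0$. Otherwise, \eqref{eq:flip1} gives $h_y'\le h_y/(1-\alpha)$ for all $y$. Hence $\bar h_x'-\bar h_x\le2\alpha\bar h_x\le6\alpha L$, which proves \eqref{eq:flip2}.
\end{proof}

\subsection{Integration by parts along a path}\label{sec:step}

A \emph{path} $\gamma=(u_0,\dots,u_j)$ is a sequence of distinct vertices. Its length is $|\gamma|=j\ge0$, and $b_\gamma$ is the product of the weights of its edges, equal to $1$ if $j=0$. We write $x\in\gamma$ for vertices of $\gamma$, and $e\in\gamma$ or $S\subset\gamma$ for its edges. By \eqref{eq:rows}, for every vertex $x$,
\begin{equation}\label{eq:pathsum}
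\sum\nolimits_{\gamma\ni x,\ |\gamma|=j}b_\gamma^2\le j+1 .
\end{equation}
Fix $r:=\lceil1152L^2\rceil$. In this subsection, all paths have length at most $r$. Put $F:=K^2=-\eta^2G^2$, and define
\[
F_{(u)}:=\be_u\be_u^\top F,\qquad F_\gamma:=\Big(\prod\nolimits_{e\in\gamma}\partial_e\Big)F\quad\text{for }|\gamma|\ge1,
\]
\[
\chi_\gamma:=\min\{\chi_x^{[S]}:x\in\gamma,\ S\subset\gamma\},\qquad \Psi_\gamma:=\chi_\gamma F_\gamma W .
\]
These quantities are unchanged when $\gamma$ is reversed. We also set
\[
\pi_y:=\|\be_y^\top KW\|^2+\|\be_y^\top K^2W\|^2,\qquad\pi(\gamma):=\sum\nolimits_{y\in\gamma}\pi_y,
\]
so that $\sum_y\pi_y\le2t$.

For $|\gamma|\ge1$, we always denote by $w$ the last vertex of $\gamma$, by $e=\{v,w\}$ its last edge, and by $\gamma^-$ the path with $w$ removed. Let
\[
\tilde\chi_\gamma:=\min\big\{\chi_{\gamma^-},\chi_{\gamma^-}^{[e]}\big\},\qquad\Lambda_\gamma:=1+\sum\nolimits_{S\subset\gamma^-}\big(h_w^{[S]}\big)^2 .
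\]
Then $\chi_\gamma\le\tilde\chi_\gamma\le\chi_{\gamma^-}$, and the first two of these functions do not depend on $\sigma_e$.

\begin{lemma}[Path differences]\label{lem:path}
\leavevmode
\begin{enumerate}
\item If $\chi_\gamma>0$, then $\nF{F_\gamma}\le C\eta^2b_\gamma$ and $\nF{F_\gamma W}^2\le Cb_\gamma^2\pi(\gamma)$.
\item If $|\gamma|\ge1$ and $\tilde\chi_\gamma>0$, then $\nF{F_\gamma W}^2\le Cb_\gamma^2\big(\Lambda_\gamma\pi(\gamma^-)+\pi_w\big)$.
\item Regarding each edge as a path of length one, we have $\sum_e\nF{\Psi_e}^2\le144L^2t$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:path}]
Part (i) is immediate for $|\gamma|=0$, so let $j=|\gamma|\ge1$. Write $G_S=G^{[S]}$. For every edge $e$,
\begin{equation}\label{eq:leibniz}
\partial_e(PQ)=(\partial_eP)Q+P^{[e]}\partial_eQ,\qquad
\partial_eG=-\sigma_eG_eB_eG,\qquad
\partial_e(G^2)=-\sigma_e\big(G_eB_eG^2+G_e^2B_eG\big).
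\end{equation}
Apply these rules successively for the edges of $\gamma$, and expand each $B_e$. This expresses $F_\gamma$ as a sum of at most $C$ matrices
\begin{equation}\label{eq:term}
\pm\eta^2b_\gamma\,\big(G_{S_0}^{a_0}\be_{x_1}\big)\prod_{i=1}^{j-1}\big(G_{S_i}^{a_i}\big)_{y_ix_{i+1}}\,\big(\be_{y_j}^\top G^{a_j}\big).
\end{equation}
Here $a_i\in\{1,2\}$, $S_i\subset\gamma$, and the pairs $\{x_i,y_i\}$ list the edges of $\gamma$ in some order. The last resolvent is never flipped, and
\begin{equation}\label{eq:last}
\eta^2\|\be_y^\top G^aW\|\le\pi_y^{1/2},\qquad a\in\{1,2\}.
\end{equation}
If $\chi_\gamma>0$, every resolvent factor in \eqref{eq:term} has norm at most $3L$. Together with \eqref{eq:last}, this proves (i).

Suppose only that $\tilde\chi_\gamma>0$. Then $\bar h_x^{[S]}\le3L$ for all $x\in\gamma^-$ and $S\subset\gamma$. We claim that
\begin{equation}\label{eq:hw}
h_w^{[S]}\le C\Lambda_\gamma^{1/2},\qquad S\subset\gamma .
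\end{equation}
This is clear if $e\notin S$. Let $S=S'\cup\{e\}$ with $S'\subset\gamma^-$. By \eqref{eq:flip1},
\[
h_w^{[S]}\le h_w^{[S']}+18Lb_e\big(h_w^{[S]}+h_w^{[S']}\big).
\]
If $b_e\le1/(36L)$, this gives $h_w^{[S]}\le3h_w^{[S']}$. Otherwise $h_w^{[S]}\le\bar h_v^{[S]}/b_e\le108L^2$. This proves \eqref{eq:hw}.

The vertex $w$ occurs exactly once among the indices in \eqref{eq:term}. Each scalar factor therefore has an index in $\gamma^-$, and is bounded by $3L$. If $y_j=w$, then $x_1\in\gamma^-$, and the product of \eqref{eq:term} with $W$ has Frobenius norm at most $Cb_\gamma\pi_w^{1/2}$. If $y_j\ne w$, this norm is at most $Cb_\gamma\Lambda_\gamma^{1/2}\pi(\gamma^-)^{1/2}$ by \eqref{eq:hw}. This proves (ii).

Finally, \eqref{eq:leibniz} and \eqref{eq:last} give $\nF{\Psi_e}\le6Lb_e(\pi_v^{1/2}+\pi_w^{1/2})$. Hence $\sum_e\nF{\Psi_e}^2\le72L^2\sum_y\pi_y$ by \eqref{eq:rows}, which proves (iii).
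\end{proof}

The errors made in starting a path and in extending it by one edge are
\[
\Upsilon_{(u)}:=(1-\chi_u)F_{(u)}W,\qquad
\Upsilon_\gamma:=\partial_e\big[\Psi_{\gamma^-}-\chi_\gamma(\partial_eF_{\gamma^-})W\big]\quad\text{for }|\gamma|\ge1.
\]
The matrix $\chi_\gamma(\partial_eF_{\gamma^-})W$ equals $\Psi_\gamma$ if $|\gamma|\ge2$. If $|\gamma|=1$, it equals $\be_{u_0}\be_{u_0}^\top\Psi_\gamma$.

\begin{lemma}[Total error]\label{lem:error}
We have $\sum_{|\gamma|\le r}\nL{\Upsilon_\gamma}^2\le C\mathcal Q$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:error}]
\step{A single path} For $|\gamma|\ge1$,
\[
\Upsilon_\gamma=\partial_e\big[(\chi_{\gamma^-}-\tilde\chi_\gamma)F_{\gamma^-}W\big]
+\tilde\chi_\gamma\,\frac{F_{\gamma^-}+F_{\gamma^-}^{[e]}}2\,\partial_eW
+\partial_e\big[(\tilde\chi_\gamma-\chi_\gamma)(\partial_eF_{\gamma^-})W\big].
\]
By Lemma~\ref{lem:path}(i), the middle term has Frobenius norm at most $C\eta^2b_{\gamma^-}\nF{\partial_eW}$. Both square brackets vanish outside the event
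\[
\Xi_\gamma:=\{\chi_{\gamma^-}>0,\ \chi_\gamma<1\}.
\]
On this event, \eqref{eq:flip2} gives
\[
\chi_{\gamma^-}-\tilde\chi_\gamma\le36b_e\max_{S\subset\gamma^-}\big(h_v^{[S]}+h_w^{[S]}\big)\le Cb_e\Lambda_\gamma^{1/2}.
\]
Apply Lemma~\ref{lem:path}(i) to the first bracket and Lemma~\ref{lem:path}(ii) to the second. Since $\partial_e$ is a contraction on $L^2$, we obtain
\[
\nL{\Upsilon_\gamma}^2\le C\eta^4b_{\gamma^-}^2\nL{\partial_eW}^2+Cb_\gamma^2\,\E\big[\one_{\Xi_\gamma}\big(\Lambda_\gamma\pi(\gamma^-)+\pi_w\big)\big].
\]
Also $\nF{\Upsilon_{(u)}}^2\le\one\{\chi_u<1\}\pi_u$. Summing with \eqref{eq:pathsum} gives
\begin{equation}\label{eq:sumerr}
\sum\nolimits_\gamma\nL{\Upsilon_\gamma}^2\le C\eta^4\cE(W)+C\,\E\sum\nolimits_y\omega_y\pi_y,
\end{equation}
where
\[
\omega_y:=\one\{\chi_y<1\}+\sum_{1\le|\gamma|\le r}b_\gamma^2\one_{\Xi_\gamma}\big(\Lambda_\gamma\one\{y\in\gamma^-\}+\one\{y=w\}\big).
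\]

\step{The weights are bounded} Fix $\gamma^-$ with $\chi_{\gamma^-}>0$. The definition of $\bar h_v$ gives $\sum_wb_{vw}^2\Lambda_\gamma\le1+9\cdot2^rL^2$. Together with \eqref{eq:pathsum}, this shows that $\|\omega\|_\infty\le C$. Next,
\[
\pi_y\le4\rho_{yy}+2\|\be_y^\top(1-K)W\|^2+2\|\be_y^\top(1-K^2)W\|^2 ,
\]
and the last two terms sum over $y$ to at most $10\Tr A\rho$. If $\omega\neq0$, the vector $\omega/\max\{\|\omega\|_\infty,\|\omega\|_1/M\}$ is admissible in the definition of $\Phi_M$. Since $\Phi_M(\rho)\le t$, we conclude that
\begin{equation}\label{eq:omega}
\sum\nolimits_y\omega_y\pi_y\le C\Big(\Tr A\rho+\Phi_M(\rho)+\frac{t\|\omega\|_1}{M}\Big).
\end{equation}

\step{The total weight} If $\chi_\gamma<1$, the maximum of $\bar h_x^{[S]}$ over $x\in\gamma$ and $S\subset\gamma$ exceeds $2L$, and $\Lambda_\gamma$ is at most $C$ times its square. Hence \eqref{eq:zbar} gives
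\[
\|\omega\|_1\le C\sum_{|\gamma|\le r}b_\gamma^2\sum_{x\in\gamma}\sum_{S\subset\gamma}\bar z_x^{[S]}.
\]
We have $t^{[S]}\le2t+2\nF{W-W^{[S]}}^2$ and $\nL{W-W^{[S]}}\le2\sum_{e\in S}\nL{\partial_eW}$. Flipping $S$ preserves the law of $\sigma$, so
\[
\E\big[t\,\bar z_x^{[S]}\big]=\E\big[t^{[S]}\bar z_x\big]\le2\E[t\bar z_x]+C\eta^{-4}\sum\nolimits_{e\in\gamma}\nL{\partial_eW}^2 .
\]
By \eqref{eq:zbar} and \eqref{eq:pathsum}, it follows that $\E[t\|\omega\|_1]\le C\E[tZ]+C\eta^{-4}\cE(W)$. Since $\eta^{-4}/M\le\eta^4$, substitution into \eqref{eq:omega} and \eqref{eq:sumerr} completes the proof.
\end{proof}

\subsection{Fourier decomposition along paths}\label{sec:fourier}

\begin{proof}[Proof of Proposition \ref{prop:hardy}]
Put $\Psi:=FW$. The functions $\sigma_S\be_u\be_v^\top$ form an orthonormal basis of the matrix-valued $L^2$ space. Call $(S,u,v)$ \emph{admissible} if the set of vertices of odd degree in $S$ is the symmetric difference $\{u\}\triangle\{v\}$. Since $\Psi$ is covariant, only admissible triples occur in its expansion.

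For each admissible triple, fix a path from $u$ to $v$ whose edges lie in $S$, taking the path $(u)$ if $u=v$. Such a path exists because every component of $S$ has an even number of vertices of odd degree.

Let $\Pi_\gamma$ be the orthogonal projection onto the span of the admissible basis elements whose chosen path begins with $\gamma$. Let $\Pi_\gamma^\circ$ correspond to those whose chosen path equals $\gamma$. These projections have the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\Pi_\gamma\partial_e=\Pi_\gamma$ for every $e\in\gamma$. For $\gamma=(u_0,\dots,u_j)$, the projection $\Pi_\gamma$ depends only on row $u_0$ of its argument, and $\Pi^\circ_\gamma$ only on the entry $(u_0,u_j)$.
\item The $\Pi_\gamma$ with $|\gamma|=j$ are mutually orthogonal. Each $\Pi_\gamma$ is the orthogonal sum of $\Pi_\gamma^\circ$ and the projections of the one-edge extensions of $\gamma$.
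\item The $\Pi_\gamma$ with a given last edge, of all lengths, are mutually orthogonal, because a path uses each edge at most once.
\end{enumerate}

\step{Telescoping from both ends} Let $|\gamma|=j\le r$. Let $\gamma_i$ be its initial segment of length $i$, and $\bar\gamma_i$ the initial segment of length $i$ of the reversed path. If $j\ge1$, let $e(\gamma)$ be the last edge. By (a),
\[
\Pi_\gamma(\Psi-\Psi_\gamma)=\sum_{i=0}^j\Pi_\gamma\Upsilon_{\gamma_i},\qquad
\Pi_\gamma(\Psi_{e(\gamma)}-\Psi_\gamma)=\sum_{i=2}^j\Pi_\gamma\Upsilon_{\bar\gamma_i}.
\]
For fixed $i$ and $j$, group the paths according to $\gamma_i$. By (b) and Bessel's inequality,
\[
\sum_{|\gamma|=j}\nL{\Pi_\gamma\Upsilon_{\gamma_i}}^2\le\sum_{|\gamma'|=i}\nL{\Upsilon_{\gamma'}}^2 .
\]
The same holds with $\bar\gamma_i$ in place of $\gamma_i$. Lemma~\ref{lem:error} therefore gives
\begin{equation}\label{eq:tele}
\sum_{|\gamma|\le r}\nL{\Pi_\gamma(\Psi-\Psi_\gamma)}^2+\sum_{1\le|\gamma|\le r}\nL{\Pi_\gamma(\Psi-\Psi_{e(\gamma)})}^2\le C\mathcal Q .
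\end{equation}
Set $T_j:=\sum_{|\gamma|=j}\nL{\Pi_\gamma\Psi}^2$. Then $T_0=\nL{\Psi}^2$, and $T_j$ is nonincreasing by (b).

\step{Short paths} By Lemma~\ref{lem:path}(i), $|(\Psi_\gamma)_{u_0u_j}|\le C\eta^2b_\gamma\|W\be_{u_j}\|$. Using (a), (b), \eqref{eq:pathsum} and \eqref{eq:tele}, we get
\[
T_0-T_r=\sum_{|\gamma|<r}\nL{\Pi_\gamma^\circ\Psi}^2\le C\eta^4\E t+C\mathcal Q\le C\mathcal Q .
\]

\step{Long paths} By \eqref{eq:tele}, (c) and Lemma~\ref{lem:path}(iii),
\[
rT_r\le\sum_{j=1}^rT_j\le2\sum_e\sum_{\gamma:\,e(\gamma)=e}\nL{\Pi_\gamma\Psi_e}^2+C\mathcal Q\le288L^2\,\E t+C\mathcal Q .
\]
The coefficient $288L^2$ does not depend on $r$. Our choice of $r$ now gives $T_0\le\frac14\E t+C\mathcal Q$. Finally,
\[
t\le2\nF{\Psi}^2+2\nF{(1-K^2)W}^2\le2\nF{\Psi}^2+8\Tr A\rho .
\]
Hence $\E t\le\frac12\E t+C\mathcal Q$, which proves the proposition.
\end{proof}

\section{Semilocalization}\label{sec:semi}

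We retain the setting of Section~\ref{sec:hardy}. Section~\ref{sec:select} constructs a covariant matrix of small energy $\cE(W)$ that detects every delocalized state near $E$. Section~\ref{sec:fixed} applies Proposition~\ref{prop:hardy} to it, and Section~\ref{sec:complete} takes a union over energies.

\subsection{Stable selection of a delocalized state}\label{sec:select}

For $\beta\ge1$ and $\kappa>0$, consider the functional
\[
\cF_\sigma(\rho):=\beta\big[\Tr A\rho+\Phi_M(\rho)-\kappa\Tr\rho\big]+\Tr(\rho\log\rho-\rho)
\]
on the real positive semidefinite matrices of trace at most one. It is continuous and strictly convex, so it has a unique minimizer. As is usual in convex optimization, the entropy makes this minimizer stable.

\begin{lemma}[Stable selection]\label{lem:select}
Let $\rho=\rho(\sigma)$ be the minimizer, $W=\rho^{1/2}$ and $t=\Tr\rho$. Assume that $Ne^{-\beta\kappa}\le1$. Then $W$ is covariant, and the following hold.
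\begin{enumerate}
\item $\Tr A\rho+\Phi_M(\rho)\le2\kappa t+Ne^{-\beta\kappa}$.
\item If some real $\rho_0\ge0$ of trace one satisfies $\Tr A\rho_0+\Phi_M(\rho_0)\le\kappa/2$, then $t\ge1/4$.
\item $\cE(W)\le\beta^2\eta^{-2}\E t$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:select}]
Covariance follows from uniqueness, since $A$ is covariant and the other terms are invariant under conjugation by diagonal sign matrices. The scalar inequality $x\log x-x\ge-\beta\kappa x-e^{-\beta\kappa}$ gives
\[
\cF_\sigma(\rho)\ge\beta\big[\Tr A\rho+\Phi_M(\rho)-2\kappa t\big]-Ne^{-\beta\kappa}.
\]
Comparison with $\cF_\sigma(0)=0$ proves (i). Comparison with $\cF_\sigma(\rho_0)\le-\beta\kappa/2-1$ proves (ii).

For (iii), note that $\rho$ is positive definite. Otherwise, replacing it by $(1-s)\rho+s/N$ with small $s>0$ would lower $\cF_\sigma$, because $x\log x$ has slope $-\infty$ at zero. The entropy term is thus differentiable at $\rho$, with gradient $\log\rho$. The remaining terms are convex. First-order optimality therefore gives, for every competitor $\rho'$,
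\begin{equation}\label{eq:klein}
\cF_\sigma(\rho')-\cF_\sigma(\rho)\ge\Tr\big(\rho'\log\rho'-\rho'\log\rho-\rho'+\rho\big)\ge\nF{\rho'^{1/2}-\rho^{1/2}}^2 .
\end{equation}
The last step is Klein's inequality: expand in eigenbases of $\rho$ and $\rho'$, and use $x\log(x/y)-x+y\ge(\sqrt x-\sqrt y)^2$.

Fix an edge $e$, let a prime denote flipping $e$, and put $\Delta_e=A-A'$. Adding \eqref{eq:klein} to its counterpart for the flipped signs gives
\[
2\nF{W'-W}^2\le\beta\Tr\Delta_e(\rho'-\rho)=\beta\Tr\big[(W'-W)\Delta_e(W'+W)\big].
\]
Hence $\nF{W'-W}\le\frac\beta2(\nF{\Delta_eW}+\nF{\Delta_eW'})$. The two terms on the right have the same law, so $\nL{\partial_eW}\le\frac\beta2\nL{\Delta_eW}$. Since $W$ is real and $K-K'=2\ii\eta\sigma_eG'B_eG$,
\[
\sum_e\nF{\Delta_eW}^2\le\sum_e\nF{(K-K')W}^2\le4\sum_e\nF{B_eGW}^2\le4\nF{GW}^2\le4\eta^{-2}t,
\]
where we used \eqref{eq:rows}. This proves (iii).
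\end{proof}

\subsection{A fixed energy}\label{sec:fixed}

The parameter $M$ must be deterministic, whereas $Z$ is random. The following estimate, proved in Appendix~\ref{app}, lets us compare the two.

\begin{lemma}\label{lem:conc}
There is an absolute constant $C$ such that $\Prob\{|Z^{1/2}-\E Z^{1/2}|>Cs\eta^{-4}\}\le15e^{-s}$ for all $s>0$.
\end{lemma}

Fix $\eps\in(0,1)$, and choose
\[
\ell:=\log N,\qquad\eta:=\ell^{-3},\qquad\beta:=\ell^2,\qquad L:=6\eps^{-2},\qquad\kappa:=\frac1{8C_0(L)} .
\]
Let $P_U$ denote the orthogonal projection onto the coordinates in $U$.

\begin{proposition}\label{prop:fixed}
Let $N\ge N_0(\eps)$ and $E\in\R$. With probability at least $1-e^{-c\ell^2}$, there is a set $U_E\subset[N]$ such that
\[
|U_E|\le C\ell\,(Z+\ell^{28}),\qquad A+P_{U_E}\ge\kappa/4 .
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
Put $\bar Z:=(\E Z^{1/2}+\ell^{14})^2$ and $M:=\ell\bar Z\ge\ell^{29}\ge\eta^{-8}$. By Lemma~\ref{lem:conc}, with probability at least $1-e^{-c\ell^2}$,
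\begin{equation}\label{eq:Zbar}
Z\le\bar Z\le2Z+8\ell^{28}.
\end{equation}
Take $W$ from Lemma~\ref{lem:select}. Since $t\le1$ and $Z\le2N\ell^{12}$,
\[
\E[Zt]/M\le\ell^{-1}\E t+Ne^{-c\ell^2}.
\]
Proposition~\ref{prop:hardy} and parts (i) and (iii) of Lemma~\ref{lem:select} now give
\[
\E t\le C_0\big(2\kappa+\ell^{-1}+\ell^{-12}+\ell^{-2}\big)\E t+C_0N\big(e^{-\kappa\ell^2}+e^{-c\ell^2}\big).
\]
For large $N$, the coefficient of $\E t$ on the right is at most $1/2$. After decreasing $c$, we obtain $\Prob\{t\ge1/4\}\le e^{-c\ell^2}$.

Suppose that $t<1/4$ and that \eqref{eq:Zbar} holds. By Lemma~\ref{lem:select}(ii),
\[
\min_{\rho_0\ge0,\ \Tr\rho_0=1}\ \max_{\theta\in[0,1]^N,\ \sum\theta_u\le M}\ \Tr\big[(A+\diag\theta)\rho_0\big]\ge\kappa/2 .
\]
Both sets are convex and compact, and the function is affine in each variable. The minimax theorem yields one admissible $\theta$ with $A+\diag\theta\ge\kappa/2$. Let $U_E:=\{u:\theta_u>\kappa/4\}$. Then $|U_E|\le4M/\kappa$ and $\diag\theta\le P_{U_E}+\kappa/4$. Together with \eqref{eq:Zbar}, this proves both assertions.
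\end{proof}

\subsection{Completing the proof}\label{sec:complete}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition on the diagonal and on the absolute values of the entries. If $\varsigma=0$, the matrix is diagonal and the theorem is trivial. Otherwise, rescale so that $\varsigma=1$. We are then in the setting of Section~\ref{sec:hardy}.

Every eigenvalue lies within $\sqrt N$ of a diagonal entry. Hence there is a deterministic set of at most $N^2$ points of the grid $\ell^{-4}\mathbb Z$ that contains all grid points within $\ell^{-4}$ of the spectrum. We work on the event that Proposition~\ref{prop:fixed} holds at all these points. Its probability is at least $1-e^{-c\ell^2}$, after decreasing $c$. Define
\[
\fm(J):=\sum\nolimits_u\nu_u(J)\,\one\{\nu_u(J)\ge\ell^{-30}\},\qquad J_E:=[E-\eps/2,E+\eps/2].
\]
The spectral theorem gives $h_u^2\le32\eps^{-4}+2\ell^{12}\nu_u(J_E)$. Since $L^2=36\eps^{-4}$,
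\[
z_u\le(h_u^2-L^2)_+\le\big(2\ell^{12}\nu_u(J_E)-4\big)_+ .
\]
Therefore $Z\le2\ell^{12}\fm(J_E)$, and
\begin{equation}\label{eq:UE}
|U_E|\le C\big(\ell^{13}\fm(J_E)+\ell^{29}\big).
\end{equation}

Let $\psi$ be a unit eigenvector whose eigenvalue is within $\ell^{-4}$ of $E$. Then $\langle\psi,A\psi\rangle\le\ell^{-2}$, so for large $N$,
\begin{equation}\label{eq:mass}
\sum\nolimits_{u\in U_E}\psi(u)^2\ge\kappa/8 .
\end{equation}
If $\fm(J_E)$ were zero, \eqref{eq:UE} and \eqref{eq:mass} would give a coordinate with $\nu_u(J_E)\ge\psi(u)^2\ge c\ell^{-29}\ge\ell^{-30}$, a contradiction. Thus $\fm(J_E)\ge\ell^{-30}$, and \eqref{eq:UE} yields $|U_E|\le\ell^{60}\fm(J_E)$.

Given $I$, let $U$ be the union of the sets $U_E$ over the grid points within $\ell^{-4}$ of an eigenvalue in $I$. The corresponding intervals $J_E$ lie in $I^\eps$, and each real number belongs to at most $2\ell^4$ of them. Consequently,
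\[
|U|\le2\ell^{64}\,\fm(I^\eps).
\]
Since $\fm\le\fn$, this and \eqref{eq:mass} prove (i). Summing the mass on $U$ over an orthonormal basis of eigenvectors with eigenvalues in $I$ gives $\kappa\,\fn(I)/8\le|U|$. As $\fm(I^\eps)\le|\{u:\nu_u(I^\eps)\ge\ell^{-30}\}|$, part (ii) follows.
\end{proof}

\section{Locality and its applications}\label{sec:cons}

This section deduces the remaining results from Theorem~\ref{thm:main} and then discusses sharpness. We continue to write $\ell=\log N$.

\subsection{Local approximate eigenvectors}

\begin{lemma}[Polynomial filter]\label{lem:filter}
Let $B$ be real symmetric with $\|B-\lambda\|\le T$, where $T>0$, and let $\eps\in(0,1)$. Suppose that $\|\ba\|\le1$ and
\[
\|\one_{[\lambda-\eps T/4,\,\lambda+\eps T/4]}(B)\ba\|^2\ge\ell^{-65}.
\]
If $N$ is large and $k\ge C\log\ell$, there is a unit vector $\xi\in\cK_k(B,\ba)$ with $\|(B-\lambda)\xi\|\le\eps T$.
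\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:filter}]
Put $m=\lfloor k/2\rfloor$ and $\xi=(1-(B-\lambda)^2/T^2)^m\ba$. Then $\|\xi\|^2\ge\ell^{-65}(1-\eps^2/16)^{2m}$. The spectral component of $\xi$ at distance more than $\eps T/2$ from $\lambda$ has squared norm at most $(1-\eps^2/4)^{2m}$. For $k\ge C\log\ell$, this is at most $\eps^2\|\xi\|^2/4$. Hence $\|(B-\lambda)\xi\|^2\le\eps^2T^2\|\xi\|^2/2$, and it remains to normalize $\xi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:local}]
We may assume that $H\ne0$. Apply Theorem~\ref{thm:main}(ii) with $\eps/4$ and $I=\{\lambda\}$. Since $\varsigma\le\|H\|$, some $\nu_u$ gives mass at least $\ell^{-65}$ to the points within $\eps\|H\|/4$ of $\lambda$. Lemma~\ref{lem:filter}, with $T=2\|H\|$ and $\eps/2$ in place of $\eps$, provides $\xi$. If $|\lambda|=\|H\|$, we also get
\[
\|H^k\be_u\|^2\ge\ell^{-65}\big((1-\eps/4)\|H\|\big)^{2k}.
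\]
This proves the upper bound in \eqref{eq:norm}. The lower bound is trivial.
\end{proof}

\subsection{Linearization of the correlation matrix}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
The row norms of $X$ and the number $\fc$ depend only on the absolute values of the data. With $\hat Y=\fc^{-1/2}Y$, the matrix
\[
H:=\begin{pmatrix}0&\hat Y\\ \hat Y^\top&-1\end{pmatrix}
\]
is therefore sign-symmetric, with $\varsigma=1$. The block $-1$ separates the kernel of $Y$ from the small eigenvalues of $R$.

Let $\bv$ be a unit eigenvector of $R$ with eigenvalue $\lambda$, and let $x=x(\lambda)\ge0$ solve $x(x+1)=\lambda/\fc$. Then $(\bv,\hat Y^\top\bv/(x+1))$ is an eigenvector of $H$ with eigenvalue $x$, and its norm is at least one. Its normalization $\psi$ satisfies
\begin{equation}\label{eq:probe}
|\psi(u)|\le|\langle\bv,\ba_u\rangle|,\qquad u\in[N].
\end{equation}
An orthonormal eigenbasis of $R$ gives $p$ orthonormal eigenvectors of $H$ in this way. The other $n$ eigenvalues of $H$ are at most $-1$, by the min--max principle. If $|x(\lambda')-x(\lambda)|\le\eps/2$, then
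\[
|\lambda'-\lambda|\le\fc\,\tfrac\eps2\,(2x(\lambda)+2)\le\eps(\lambda+\fc).
\]
Apply Theorem~\ref{thm:main}, with $\eps/2$, to the set of numbers $x(\lambda)$ for which $\lambda\in I$ is an eigenvalue. By \eqref{eq:probe}, its two conclusions imply (i) and (ii).

For (iii), use (ii) with $\eps/8$ and $I=\{\lambda\}$. Since $\lambda+\fc\le2\lambda_1$, some $\ba_u$ has spectral mass at least $\ell^{-65}$ within $\eps\lambda_1/4$ of $\lambda$. Lemma~\ref{lem:filter} with $T=\lambda_1$ provides $\xi$. For $\lambda=\lambda_1$, we obtain $\langle\ba_u,R^k\ba_u\rangle\ge\ell^{-65}((1-\eps/4)\lambda_1)^k$, which gives the upper bound on $\lambda_1$. The lower bound follows from $\|\ba_u\|\le1$.
\end{proof}

\subsection{Random signings}

\begin{proof}[Proof of Corollary \ref{cor:sign}]
For (i), let $d$ be the degree of $\Gamma$, and fix $\eps\in(0,1)$. By Corollary~\ref{cor:local}, with probability tending to one, each eigenvalue $\lambda$ admits a unit vector $\xi$ that is supported in a ball of radius $k_N-1$ and satisfies $\|(H_N-\lambda)\xi\|\le\eps d$. Copy $\xi$ and the signs of the concentric ball of radius $k_N$ to $\Gamma$, and extend the signing arbitrarily. This shows that $\operatorname{dist}(\lambda,\Sigma)\le\eps d$.

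Conversely, let $\lambda\in\Sigma$. Some signing of $\Gamma$ has a unit approximate eigenvector for $\lambda$, with error at most $\eps$, supported in a ball of some finite radius $m$. The number of disjoint balls of radius $m+1$ that fit in $\mathcal G_N$ tends to infinity. Each carries the required sign pattern independently, with a fixed positive probability. Hence, with probability tending to one, $H_N$ has an eigenvalue within $\eps$ of $\lambda$. A finite $\eps$-net of $\Sigma$ completes the proof of (i).

For (ii), write $d=d_N$. A connected graph with at most one cycle has an orientation with all out-degrees at most one. For an edge oriented from $v$ to $w$, use
\[
2|\xi(v)\xi(w)|\le(d-1)^{1/2}\xi(v)^2+(d-1)^{-1/2}\xi(w)^2 .
\]
Summation shows that every signing of such a graph, with degrees at most $d$, has norm at most $2\sqrt{d-1}$. The vector $H_N^k\be_u$ depends only on the ball of radius $k$ around $u$. Thus
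\begin{equation}\label{eq:tree}
\|H_N^k\be_u\|\le\big(2\sqrt{d-1}\big)^k
\end{equation}
whenever that ball contains at most one cycle. Now apply \eqref{eq:norm}.
\end{proof}

\subsection{Sharpness}\label{sec:sharp}

We use the fact that, for infinitely many $m$, there is a cubic graph $\mathcal H_m$ on $m$ vertices whose balls of radius $k(m)=\lfloor c_1\log m\rfloor$ are trees. Here $c_1>0$ is an absolute constant \cite{ES}.

\step{The depth} Take $4^m$ disjoint copies of $\mathcal H_m$, so that $N=m4^m$ and $k(m)\asymp\log\log N$. A given copy receives only positive signs with probability $2^{-3m/2}$. Hence a random signing has the eigenvalue $3$ with probability tending to one. On the other hand, \eqref{eq:tree} gives $\|H^k\be_u\|^{1/k}\le2\sqrt2$ for all $k\le k(m)$. So the order $\log\log N$ cannot be lowered in Corollary~\ref{cor:local} or Corollary~\ref{cor:sign}. The same bound gives
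\begin{equation}\label{eq:invisible}
\nu_u([2.9,\infty))\le(2\sqrt2/2.9)^{2k(m)} .
\end{equation}
Thus the threshold in Theorem~\ref{thm:main}(ii) must decay at least as a power of $\log N$.

\step{The mass} Take a star with $N-1$ leaves and weights $(N-1)^{-1/2}$. For every signing, the spectrum is $\{-1,0,1\}$ and the eigenvalue $1$ is simple. Its eigenvector spreads half of its mass evenly over the leaves. So the mass in Theorem~\ref{thm:main}(i) cannot be replaced by $1-o(1)$.

\step{The symmetry} On the edges of $\mathcal H_N$, put independent entries equal to $1$ with probability $1-N^{-2}$, and to $1-N^2$ otherwise. They are centered. With probability tending to one, $H$ is the adjacency matrix, and it has the eigenvalue $3$. By \eqref{eq:invisible} with $m=N$, every $\nu_u([2.9,\infty))$ is polynomially small in $N$. Thus Theorem~\ref{thm:main}(ii) fails for general independent centered entries.

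\appendix
\section{Concentration of the resonant mass}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:conc}]
Put $f=Z^{1/2}$. We first show that, for all $\sigma$,
\begin{equation}\label{eq:grad}
\sum\nolimits_e\big(f-f^{[e]}\big)_+^2\le\tau^2,\qquad\tau:=C\eta^{-4},
\end{equation}
with an absolute constant $C$. By \eqref{def:Z}, $f$ is the Frobenius distance from $(G,G^2)$ to the convex set of pairs $(P,Q)$ with $\|P\be_u\|^2+\|Q\be_u\|^2\le L^2$ for all $u$. It is thus a convex $1$-Lipschitz function of $(G,G^2)$. A subgradient provides matrices $V_1,V_2$ of Frobenius norm at most one, not depending on $e$, such that
\[
f-f^{[e]}\le|\Tr V_1(G_e-G)|+|\Tr V_2(G_e^2-G^2)| .
\]
Apply the resolvent identity twice, and then differentiate in the spectral parameter. This gives
\[
G_e-G=G\Theta_eG,\qquad G_e^2-G^2=G^2\Theta_eG+G\Theta_eG^2+G\dot\Theta_eG,
\]
where $\Theta_e=2\sigma_eB_e+4B_eG_eB_e$ and $\dot\Theta_e=4B_eG_e^2B_e$. Both matrices are supported on the $2\times2$ block $e\times e$, and
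\[
\|\Theta_e\|\le6b_e\eta^{-1},\qquad\|\dot\Theta_e\|\le4b_e\eta^{-2}.
\]
Each of the four resulting traces has the form $\Tr Q\Theta_e$ with $\nF Q\le\eta^{-3}$, or $\Tr Q\dot\Theta_e$ with $\nF Q\le\eta^{-2}$, where $Q$ does not depend on $e$. By \eqref{eq:rows}, $\sum_eb_e^2\nF{Q|_{e\times e}}^2\le\nF Q^2$. This proves \eqref{eq:grad}.

We conclude with the standard passage from the Poincar\'e inequality to exponential tails; see \cite[Section 3.6]{BLM}. Subtract the mean from $f$. Applying \eqref{eq:grad} before and after a flip gives $|f-f^{[e]}|\le\tau$. For $|a|\tau\le1$ and $g=e^{af/2}$, we therefore have
\[
\operatorname{Var}g\le\sum_e\E(\partial_eg)^2=\frac12\sum_e\E\big[(g-g^{[e]})^2\one\{f>f^{[e]}\}\big]\le\frac{a^2\tau^2}2\,\E g^2 .
\]
Hence $\E e^{af}\le e^{a^2\tau^2}(\E e^{af/2})^2$. Iteration gives $\E e^{\pm f/\tau}\le e^2$, and Markov's inequality completes the proof.
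\end{proof}

\end{document}
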